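# Long-Range Order in the Random Field $O(N)$ Chain: A Necessary and Sufficient Condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the one-dimensional ferromagnet with $N$-component unit spins, $N\ge2$, and a long-range coupling $J(r)$, in an isotropic Gaussian random field of strength $\varepsilon$. For decreasing couplings of regular decay we prove that the model is spontaneously magnetized for some $\varepsilon>0$ and some temperature $T>0$ if and only if the series $B=\sum_r r^{-4}J(r)^{-2}$ converges. This locates the Imry–Ma threshold exactly. For example, the coupling $r^{-3/2}(\log r)^p$ produces order precisely when $p>1/2$. We also show that the deficit $1-M$ of the spontaneous magnetization is of the order $\min\{1,\varepsilon^2B+T\}$, as predicted by Larkin's linear theory. The proof uses neither correlation inequalities nor reflection positivity.

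**Contents**

1. Introduction. Formulation of the Main Results.
2. Reformulation in Terms of Block Spins. Strategy of the Proof.
3. Formulation of Auxiliary Theorems.
4. Rotations of the Random Field. The Proof of Theorem 1.1.
5. Estimates in the Region of Small Oscillations. The Proof of Theorem 3.1.
6. Estimates in the Region of Large Oscillations. The Proof of Theorem 3.2.
7. Summation over the Scales. The Proof of Theorem 3.3.
8. Estimates of the Boundary Free Energy. The Proof of Theorems 3.4 and 1.2.

Appendix. References.

## 1. Introduction. Formulation of the Main Results.

The model of this paper has a spin $\sigma_x\in\mathbb S^{N-1}$, $N\ge2$, at each site $x\in\mathbb Z$. Given summable couplings $J(r)\ge0$, $r=1,2,\dots$, the exchange energy in a finite interval $\Lambda$ is
$$
H_\Lambda(\sigma)=\frac12\sum_{x,y\in\Lambda,\ x<y}J(y-x)\,|\sigma_x-\sigma_y|^2 .
$$
Let $h_x$, $x\in\mathbb Z$, be independent standard Gaussian vectors in $\mathbb R^N$. Fix $T>0$ and $\varepsilon\ge0$. For a continuous function $G$ of the spins in $\Lambda$ put
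$$
F_\Lambda[G]=T\log\int\exp\Big\{-\frac1T\Big(G(\sigma)-\varepsilon\sum_{x\in\Lambda}h_x\cdot\sigma_x\Big)\Big\}\,d\sigma ,
\tag{1.1}
$$
where $d\sigma$ is the product of the uniform probability measures. The corresponding Gibbs expectation is written $\langle\cdot\rangle$, and $\mathbb E$ denotes the average over all randomness, including that of the spins.

Let $\mathbf e$ be the first coordinate vector. The pressure in a uniform field $\mu\mathbf e$ is
$$
P(\mu)=\lim_{|\Lambda|\to\infty}\frac1{|\Lambda|}\,\mathbb E F_\Lambda\Big[H_\Lambda-\mu\sum_{x\in\Lambda}\mathbf e\cdot\sigma_x\Big].
$$
The limit exists by subadditivity. It is the same for periodic boundary conditions, because $J$ is summable. The function $P$ is even and convex, and the *spontaneous magnetization* is its right derivative at zero,
$$
M=M(T,\varepsilon)=P'(0+)\in[0,1].
$$
We ask for which couplings $M$ can be positive when $\varepsilon>0$.

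Without the random field, the chain with $J(r)=r^{-\alpha}$ is ordered at low temperatures for $1<\alpha<2$ (Kunz and Pfister [KP]; Fröhlich, Israel, Lieb and Simon [FILS]). The borderline is understood in the hierarchical version, with coupling $l_n4^{-n}$ at distance $2^n$. Dyson [Dys] showed that $\sum l_n^{-1}<\infty$ suffices for order in the Heisenberg case. Bleher and Major [BM] proved that it is also necessary, for a class of single-spin measures.

A random field moves the borderline. The argument of Imry and Ma [IM] compares the energy $L^2J(L)$ needed to turn an interval of length $L$ with the energy $\varepsilon\sqrt L$ which the field supplies. It predicts the critical exponent $\alpha=3/2$. The results of Aizenman and Wehr [AW] rule out order for $\alpha\ge3/2$. Quantitative results of this type for short-range models are due to Dario, Harel and Peled [DHP].

Existence of order has been proved for *Ising* spins. Cassandro, Orlandi and Picco [COP] treated part of the range $1<\alpha<3/2$, and Ding, Huang and Maia [DHM] treated all of it. These proofs use contours. For continuous spins, Crawford [Cra] obtained order when the random field is confined to a subspace, so that it breaks the symmetry and selects a direction. We know of no published proof of order in the $O(N)$ chain with $N\ge2$ and an isotropic random field, for any summable coupling.

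The Imry–Ma comparison does not decide the marginal case
$$
J(r)=l(r)\,r^{-3/2},\qquad l(r)\to\infty\ \text{ slowly}.
$$
Here the exchange energy wins at every large scale. But a continuous spin yields a little at each scale, and these small deviations may add up. We prove that the outcome depends on the series
$$
B=\sum_{r=1}^\infty\frac1{r^4J(r)^2}=\sum_{r=1}^\infty\frac1{r\,l(r)^2}.
\tag{1.2}
$$

**Conditions on the coupling.**

**Condition 1.** *The function $J$ is positive and non-increasing, and $J(1)=1$.*

**Condition 2.** *There are numbers $0<a\le1/2$ and $A\ge1$ such that*
$$
A^{-1}\Big(\frac Rr\Big)^{-2+a}\le\frac{J(R)}{J(r)}\le A\Big(\frac Rr\Big)^{-1-a}\qquad\text{for all }1\le r\le R .
$$

The equality $J(1)=1$ only fixes the unit of energy. Condition 2 says that the decay exponent stays inside the interval $(1,2)$. The exponent is allowed to oscillate. Throughout the paper $c$ and $C$ denote positive constants which depend only on $N$, $a$ and $A$. Any further dependence is indicated.

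**Formulation of the main results.** Put
$$
\omega(\varphi)=2\sum_{r\ge1}J(r)(1-\cos r\varphi).
$$

**Theorem 1.1** (Necessity of the condition $B<\infty$). *For all summable couplings $J\ge0$,*
$$
1-M^2\ge(N-1)\int_{-\pi}^{\pi}\Big(\frac{TM^2}{\omega(\varphi)}+\frac{\varepsilon^2M^4}{\omega(\varphi)^2}\Big)\frac{d\varphi}{2\pi},
\tag{1.3}
$$
*with the convention $0\cdot\infty=0$. In particular, if Conditions 1 and 2 hold and $B=\infty$, then $M(T,\varepsilon)=0$ for all $T>0$ and $\varepsilon>0$.*

**Theorem 1.2** (Sufficiency of the condition $B<\infty$). *Assume Conditions 1 and 2, and let $B<\infty$. Then for all $T>0$ and $\varepsilon\ge0$*
$$
c\,\min\{1,\ \varepsilon^2B+T\}\le1-M(T,\varepsilon)\le C\,(\varepsilon^2B+T).
\tag{1.4}
$$
*In particular, $M>0$ whenever $\varepsilon^2B+T<1/C$.*

**Corollary 1.3.** *Let*
$$
J(r)=r^{-3/2}(1+\gamma\log r)^p,\qquad\gamma>0,\quad\gamma|p|\le\tfrac14 .
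$$
*Then $M>0$ for some $T,\varepsilon>0$ if and only if $p>1/2$. For $J(r)=r^{-\alpha}$, $1<\alpha<2$, the same holds if and only if $\alpha<3/2$.*

The upper bound in (1.4) is the main result. Its constant is uniform in $J$ within Conditions 1 and 2, and the admissible range of $\varepsilon$ does not shrink as $T\to0$. The term $\varepsilon^2B$ is comparable to $\varepsilon^2\int\omega^{-2}$, which is the mean square displacement in Larkin's linear theory [Lar]. Thus (1.4) shows that the linear theory gives the right order of magnitude, although no uniqueness of the equilibrium state is available. We do not study the nature of the transition.

Let us indicate the origin of the tools. The rotation invariance of the law of the field is used in the way in which [SVBO] uses the statistical tilt symmetry. Theorem 1.1 combines it with a classical Bogoliubov inequality [Mer] and the Schwartz–Soffer inequality [SS], [IS]; see [Fel] for the use of the latter in the physics literature. Rotating the spins and the field together is the continuous analogue of the joint flip of Ding and Zhuang [DZ]. We count the deficit of the magnetization as a sum of transverse losses, one for each scale, as is done in [BM] for the pure hierarchical model. The combination of a conservation law with an energy comparison comes from the regularity theory of harmonic maps [SU], [DR].

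Sections 2 and 3 introduce the quantities of the proof and state four auxiliary theorems. Section 4 contains the estimates which follow from the symmetry, including a bound on the torque exerted by the random field. Sections 5–8 prove the auxiliary theorems and Theorem 1.2. The Appendix contains elementary facts about $J$ and the proof of Corollary 1.3.

## 2. Reformulation in Terms of Block Spins. Strategy of the Proof.

Conditions 1 and 2 are assumed from now on, except in the proof of (1.3). For $j\ge0$ define
$$
E_j=2^jJ(2^j),\qquad W_j=2^jE_j,\qquad l_j=2^{-j/2}W_j .
$$
Up to constants, $W_j$ is the energy needed to turn an interval of length $2^j$, and $E_j$ is the same energy per site. The following facts are checked in the Appendix. For $i\le j$,
$$
E_j\le A2^{-a(j-i)}E_i,\qquad W_i\le A2^{-a(j-i)}W_j .
\tag{2.1}
$$
In particular, consecutive terms of either sequence are comparable. Also,
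$$
\sum_{d\ge2^j}J(d)\le CE_j,\qquad\sum_{d\ge1}\min(d,2^j)J(d)\le CW_j ,
\tag{2.2}
$$
$$
cE_j\le\omega(\varphi)\le CE_j\qquad\text{for }\ \pi2^{-j-1}<|\varphi|\le\pi2^{-j}.
\tag{2.3}
$$
Each of $\sum l_j^{-2}$ and $\int\omega^{-2}$ lies between $cB$ and $CB$. The strength of the noise at scale $j$, and its total strength, are
$$
\nu_j=\frac{\varepsilon^2}{l_j^2}+\frac T{W_j},\qquad\nu=\sum_{j\ge0}\nu_j\le C(\varepsilon^2B+T).
\tag{2.4}
$$

**The boundary free energy.** If $G$ does not depend on $h$, then $F_\Lambda[G]$ is a convex function of $h$, with gradient $(\varepsilon\langle\sigma_x\rangle)_{x\in\Lambda}$. The Gaussian Poincaré inequality gives
$$
\operatorname{Var}F_\Lambda[G]\le\varepsilon^2|\Lambda|.
\tag{2.5}
$$
For an interval $I$ and a unit vector $v$ put
$$
r^I_x=\sum_{y\notin I}J(|x-y|),\qquad U_{I,v}(\sigma)=\sum_{x\in I}r_x^I\,|\sigma_x-v|^2 .
$$
If $|I|\le2^j$, then $\sum_{x\in I}r^I_x\le CW_j$, and $r_x^I\ge c_0E_j$ with $c_0=1/(4A)$.

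Suppose that $\Lambda$ is partitioned into intervals $Q$. Since $\frac12|\sigma_x-\sigma_y|^2\le|\sigma_x-v|^2+|\sigma_y-v|^2$, we have
$$
\sum_QH_Q\le H_\Lambda\le H_\Lambda+U_{\Lambda,v}\le\sum_Q(H_Q+U_{Q,v}).
\tag{2.6}
$$
Define
$$
\Phi_n=\mathbb EF_I[H_I]-\mathbb EF_I[H_I+U_{I,v}],\qquad|I|=2^n .
$$
This number does not depend on $v$. Since $F_I[H_I+sU_{I,v}]$ is convex in $s$,
$$
\mathbb EF_I[H_I]-\mathbb EF_I[H_I+sU_{I,v}]\le s\,\Phi_n\qquad\text{for }s\ge1 .
\tag{2.7}
$$
The bound $\Phi_n\le CW_n$ is trivial. We shall prove that $\Phi_n$ is a small fraction of $W_n$ for every $n$.

**A stationary spin sequence.** Fix $n$. Cut $\mathbb Z$ into consecutive *cells* of length $2^n$, with an offset which is uniformly distributed and independent of $h$. In each cell $I$, independently given $h$ and the offset, sample the spins from the Gibbs measure associated with $F_I[H_I]$. The resulting sequence $(\sigma_x)$ is stationary under $\mathbb E$. We write $\|\cdot\|$ for the $L^2$ norm with respect to $\mathbb E$.

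For an interval $I$ let $m_I$ be the average of the spins in $I$, and put
$$
u_I=\frac{m_I}{|m_I|},\qquad X_I=1-|m_I|^2=\frac1{|I|}\sum_{y\in I}|\sigma_y-m_I|^2 .
$$
If $m_I=0$ we set $u_I=\mathbf e$. For $I=I_j(x)=[x,x+2^j)$ we write $m_j(x)$, $u_j(x)$ and $X_j(x)$, and we omit the argument when $x=0$. Observe that
$$
|u_I-m_I|\le X_I,\qquad\frac1{|I|}\sum_{y\in I}|\sigma_y-u_I|^2\le2X_I ,
\tag{2.8}
$$
$$
X_I+|m_I-m_{I'}|^2\le\frac{|I'|}{|I|}X_{I'}\qquad\text{if }I\subset I'.
\tag{2.9}
$$
Given a threshold $0<t\le1/4$, we shall follow two sequences,
$$
V_j=\max_{|z|\le2^j}\|u_j(z)-u_j(0)\|,\qquad g_j=\mathbb E\big[X_j\,\mathbf 1\{X_j>t\}\big].
$$
The first measures the angles between neighbouring blocks. The second measures the contribution of blocks with a large oscillation.

**Lemma 2.1.**

*(a) $\mathbb EX_j\le\frac12\sum_{i<j}V_i^2$.*

*(b) Let the lengths of $I$ and $I'$ be powers of two between $2^i$ and $2^k$, and let their left ends differ by at most $2^{k+2}$. Then*
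$$
\|u_I-u_{I'}\|\le C\sum_{s=i}^kV_s,\qquad|m_{I'}-u_I|\le C\sum_{Q\in\mathcal Q}\sqrt{X_Q}.
$$
*Here $\mathcal Q$ is a non-random family which consists of at most $C$ intervals of each length $2^s$, $i\le s\le k+1$.*

**Proof.** We have $m_{j+1}(0)=\frac12\big(m_j(0)+m_j(2^j)\big)$. Taking the scalar product with $u_j(0)$ gives
$$
|m_{j+1}(0)|\ge\tfrac12\big(|m_j(0)|+|m_j(2^j)|\big)-\tfrac14|u_j(2^j)-u_j(0)|^2 .
$$
Thus $\mathbb E|m_{j+1}|\ge\mathbb E|m_j|-V_j^2/4$. Part (a) follows because $|m_0|=1$ and $X_j\le2(1-|m_j|)$.

The vector $u_{s+1}(x)$ lies on the shorter arc between $u_s(x)$ and $u_s(x+2^s)$, unless these two are antipodal. In either case
$$
|u_{s+1}(x)-u_s(x)|\le|u_s(x+2^s)-u_s(x)| .
$$
For $|z|\le2^s$ the difference $|u_s(x+z)-u_s(x)|$ has norm at most $V_s$. By (2.8) and (2.9) it is also at most $C\sqrt{X_Q}$, where $Q$ is an interval of length $2^{s+1}$ which contains both blocks.

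Now join $I$ to $I'$ in three stages. Double the length until it equals $2^k$, make at most four shifts of size at most $2^k$, and halve the length down to $|I'|$. Adding these steps and using (2.8) once more, we get (b). $\square$

**Strategy of the proof.** The following description is heuristic. The field exerts on a block of length $2^j$ a torque of order $\varepsilon2^{j/2}$. The exchange energy resists with stiffness $W_j$. At $T=0$ the block should therefore turn by an angle of order $\varepsilon/l_j$, and in general we expect $V_j^2\approx\nu_j$. By Lemma 2.1(a), order should survive if $\sum\nu_j$ is small.

The torque can be bounded without any information on the state of the system. To convert this bound into a bound on the angles we linearize the balance of torques. This is legitimate only where the blocks have small oscillations.

Large oscillations are controlled by an energy comparison, which needs $\Phi_k\le\delta W_k$ at smaller scales $k$. The two estimates together show that a free interval of length $2^n$ is well ordered on scales somewhat below $2^n$. We can then cut it into shorter intervals and align them at a small cost. This gives $\Phi_n\le\delta W_n$ and closes an induction on $n$.

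## 3. Formulation of Auxiliary Theorems.

The number $n$ is the scale of the cells, as in Section 2. Put
$$
b_s=\min\{1,2^{s-n}\},\qquad
\rho(j,s)=\begin{cases}W_s/W_j,&s\le j,\\ E_s/E_j,&s\ge j,\end{cases}
\qquad\kappa(j,s)=\rho(j,s)^{9/8}.
$$
The numbers $b_s$ bound the probability that an interval of length $2^s$ meets two cells. By (2.1), $\rho(j,s)\le A2^{-a|j-s|}$.

Our first theorem is the linearized balance of torques.

**Theorem 3.1.** *For all $n$, all $0<t\le1/4$ and all $j\ge0$,*
$$
V_j^2\le C\nu_j+C\sum_{s\ge0}\kappa(j,s)\big(tV_s^2+g_s+b_s\big).
\tag{3.1}
$$

The next two theorems use the following inductive hypothesis.

**Hypothesis $I(n,\delta)$.** *$\Phi_k\le\delta W_k$ for all $0\le k<n$.*

Put $\chi(p,s)=(1+p-s)^2$ for $s\le p$, and $\chi(p,s)=\kappa(p,s)$ for $s>p$.

**Theorem 3.2.** *There is a number $D_0=D_0(N,a,A)$ with the following property. For every even $D\ge D_0$ and every $0<t\le1/4$ there are $\delta>0$ and $C_*<\infty$, depending only on $D,t,N,a,A$, such that Hypothesis $I(n,\delta)$ implies*
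$$
\sum_{j=k}^{k+D/2}E_jg_j\le CE_p\sum_{s\ge k}\chi(p,s)V_s^2+C_*E_p(\nu_p+b_p)
\tag{3.2}
$$
*for all $k\ge0$, where $p=k+D$.*

It is essential that the constant $C$ in (3.1) and (3.2) depends neither on $t$ nor on $D$. This lets us solve the two inequalities together.

**Theorem 3.3.** *Let $B<\infty$. There are $D$ and $\delta>0$, depending only on $N,a,A$, such that Hypothesis $I(n,\delta)$ implies*
$$
\mathbb EX_j\le C\Big(\nu+2^{-(n-j)/D}\,\frac{E_n}{E_j}\Big),\qquad D\le j\le n .
\tag{3.3}
$$

The factor $2^{-(n-j)/D}$ is the gain which closes the induction.

**Theorem 3.4.** *Let $\delta$ be the number in Theorem 3.3. There is $\nu_*=\nu_*(N,a,A)>0$ such that $\nu\le\nu_*$ implies $\Phi_n\le\delta W_n$ for all $n\ge0$.*

## 4. Rotations of the Random Field. The Proof of Theorem 1.1.

Let $\Lambda$ be a finite set, and let $G$ be a smooth function of the spins which does not depend on $h$. Fix a coordinate plane in $\mathbb R^N$ and real numbers $f_x$, $x\in\Lambda$. Let $e^{s\mathsf A}$ be the orthogonal map of $(\mathbb R^N)^\Lambda$ which rotates the $x$-th vector in this plane by the angle $sf_x$. Its generator $\mathsf A$ is antisymmetric.

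For a function $O$ of the spins, let $\dot O$ and $\ddot O$ be the first and second derivatives of $O(e^{s\mathsf A}\sigma)$ at $s=0$. We write $\langle O;O'\rangle$ for the covariance in the Gibbs measure associated with $F_\Lambda[G]$.

**Lemma 4.1.** *For every smooth function $O$ of the spins,*
$$
T\,\mathbb E\dot O=\mathbb E\langle O;\dot G\rangle,\qquad\mathbb E\langle\dot G;\dot G\rangle=T\,\mathbb E\ddot G .
\tag{4.1}
$$
*Moreover,*
$$
\mathbb E\langle\dot G\rangle^2\le\varepsilon^2\sum_xf_x^2 .
\tag{4.2}
$$

**Proof.** Let $G_s(\sigma)=G(e^{s\mathsf A}\sigma)$. A change of variables shows that
$$
F_\Lambda[G_s](h)=F_\Lambda[G](e^{s\mathsf A}h).
\tag{4.3}
$$
Similarly, the Gibbs expectation of $O(e^{s\mathsf A}\sigma)$ for the pair $(G_s,h)$ equals that of $O$ for the pair $(G,e^{s\mathsf A}h)$. The law of $e^{s\mathsf A}h$ does not depend on $s$, so the averages of both quantities are constant. Differentiating the second quantity once and the first twice, we get (4.1).

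Write $F=F_\Lambda[G]$. The derivative of (4.3) at $s=0$ is the identity
$$
\langle\dot G\rangle=h\cdot\Psi(h),\qquad\Psi=\mathsf A\nabla F .
$$
The Jacobian matrix of $\Psi$ is $\mathsf AS$, where $S$ is the Hessian of $F$. The matrix $S$ is symmetric and positive semidefinite. Hence $\operatorname{div}\Psi=\operatorname{tr}\mathsf AS=0$.

Two Gaussian integrations by parts (see [Nua], Section 1.3) give
$$
\mathbb E(h\cdot\Psi-\operatorname{div}\Psi)^2=\mathbb E|\Psi|^2+\mathbb E\operatorname{tr}(\mathsf AS)^2 .
$$
The last trace equals $\operatorname{tr}(S^{1/2}\mathsf AS^{1/2})^2$. It is non-positive, since $S^{1/2}\mathsf AS^{1/2}$ is antisymmetric. Finally, $|\Psi|^2\le\varepsilon^2\sum f_x^2$, which proves (4.2). $\square$

**Proof of Theorem 1.1.** Let $\Lambda=\mathbb Z/L\mathbb Z$ with the periodized couplings, and let
$$
G=H_\Lambda-\mu\sum_x\sigma_x^1,\qquad\mu>0 .
$$
Put $m=\mathbb E\sigma^1_0$. Then $m\ge0$, since the averaged pressure of the torus is even and convex.

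The quadratic form $\sum_{x<y}J(f_x-f_y)^2$ on the torus has a real orthonormal basis of eigenvectors, with eigenvalues $\omega(\varphi)$, $\varphi\in(2\pi/L)\mathbb Z$. Take one such eigenvector $f$ and an index $\alpha\in\{2,\dots,N\}$. Use rotations in the plane $(1,\alpha)$, and set $O=\sum_xf_x\sigma_x^\alpha$. Then
$$
|\mathbb E\dot O|=m,\qquad\ddot G\le\omega(\varphi)+\mu .
$$
By (4.1) and the Schwarz inequality,
$$
\mathbb E\langle O;O\rangle\ge\frac{Tm^2}{\omega(\varphi)+\mu}.
$$
Gaussian integration by parts gives
$$
\mathbb E\Big[\langle O\rangle\sum_xf_xh_x^\alpha\Big]=\frac\varepsilon T\,\mathbb E\langle O;O\rangle .
$$
The sum $\sum_xf_xh_x^\alpha$ has variance one. Another application of the Schwarz inequality therefore yields
$$
\mathbb E\langle O\rangle^2\ge\frac{\varepsilon^2m^4}{(\omega(\varphi)+\mu)^2}.
$$
Add the two lower bounds, and sum over $f$ and $\alpha$. By Parseval's identity,
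$$
1-m^2\ge\sum_{\alpha\ge2}\mathbb E(\sigma_0^\alpha)^2\ge\frac{N-1}L\sum_\varphi\Big(\frac{Tm^2}{\omega(\varphi)+\mu}+\frac{\varepsilon^2m^4}{(\omega(\varphi)+\mu)^2}\Big).
$$
If $P$ is differentiable at $\mu$, then $m\to P'(\mu)\ge M$ as $L\to\infty$. Letting $\mu\downarrow0$ through such points, we obtain (1.3) by monotone convergence. The last statement of the theorem follows from $\int\omega^{-2}\ge cB$. $\square$

## 5. Estimates in the Region of Small Oscillations. The Proof of Theorem 3.1.

Fix $j$, and put $I=[0,2^j)$ and $v=u_I$. For $p\in\mathbb R^N$ let $p^\perp$ be its component orthogonal to $v$. The exterior product is normalized so that $|v\wedge p|=|p^\perp|$. Define
$$
(\mathcal Lf)(x)=\sum_{z\ne0}J(|z|)\big(f(x)-f(x+z)\big),
$$
$$
\mathcal Y^2=\nu_j+\sum_s\kappa(j,s)\big(tV_s^2+g_s+b_s\big).
$$
We have to show that $V_j\le C\mathcal Y$.

All nonlinear errors will be estimated by the next lemma. Consider a non-random finite measure $\pi$ on pairs of intervals $(Q,Q')$, each pair being labelled by integers $i\le j\le k$. We assume that the lengths of $Q$ and $Q'$ are powers of two between $2^i$ and $2^k$, and that their left ends lie in $[-2^{k+1},2^{k+1}]$. We call $\pi$ *admissible* if
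$$
\pi(i\le s)\le C\rho(j,s)\quad(s\le j),\qquad\pi(k\ge s)\le C\rho(j,s)\quad(s\ge j).
$$

**Lemma 5.1.** *If $\pi$ is admissible, then*
$$
\Big\|\int|m_Q-v|\,|u_{Q'}-v|\,d\pi\Big\|\le C\mathcal Y .
$$

**Proof.** Apply the pointwise bound of Lemma 2.1(b) to the first factor, and split each term by means of
$$
\sqrt X\le\sqrt t+\sqrt X\,\mathbf 1\{X>t\}.
$$
For the second factor use the $L^2$ bound of Lemma 2.1(b) in the terms with $\sqrt t$, and the bound $2$ in the others. The norm of the integrand is then at most
$$
C(k-i+1)\sum_{s=i}^{k+1}\big(\sqrt t\,V_s+\sqrt{g_s}\big).
$$
The variable $k-i+1$ has exponential tails under $\pi$, so its fourth moment is at most $C$. By Hölder's inequality its integral over the set $\{i\le s\le k+1\}$ is at most $C\rho(j,s)^{3/4}$. The norm in the lemma is therefore at most
$$
C\sum_s\rho(j,s)^{3/4}\big(\sqrt t\,V_s+\sqrt{g_s}\big).
$$
Since $\sum_s\rho(j,s)^{3/8}\le C$, the Schwarz inequality completes the proof. $\square$

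**Step 1. The torque.** Put
$$
\tau=\sum_{x\in I,\ y\notin I}J(|x-y|)\,\sigma_x\wedge\sigma_y .
$$
We always have $|\tau|\le CW_j$. The probability that $I$ meets two cells, or is at distance less than $2^j$ from another cell, is at most $Cb_j$.

Suppose next that $I$ lies in a cell $\Lambda$, at a distance between $2^s$ and $2^{s+1}$ from $\Lambda^c$, where $s\ge j$. This has probability at most $Cb_s$. The terms of $\tau$ with $y\notin\Lambda$ contribute at most $C2^jE_s=CW_j\rho(j,s)$.

Up to sign, each component of the remaining sum equals $\dot G$ for $G=H_\Lambda$ and $f=\mathbf 1_I$. For this choice $\ddot G\le CW_j$. By Lemma 4.1, applied with the offset fixed, the second moment of $\dot G$ is at most
$$
CTW_j+\varepsilon^22^j\le CW_j^2\nu_j .
$$
Altogether,
$$
\|\tau\|\le CW_j\mathcal Y .
\tag{5.1}
$$

**Step 2. Linearization of the torque.** Let
$$
K(x,y)=J(|x-y|)\,\mathbf 1\{x\in I,\ y\notin I\}.
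$$
Let $K_i$ be the function which, on each standard dyadic square of side $2^i$ in $\mathbb Z^2$, equals the minimum of $K$ on that square. Then $K_0=K$ and $K_{j+1}=0$. The difference $K_i-K_{i+1}$ is non-negative and constant on the squares $Q\times Q'$ of side $2^i$.

Thus there is a measure $\pi$ on pairs $Q\subset I$, $Q'\subset I^c$ of a common length $2^i$ such that
$$
\tau=W_j\int m_Q\wedge m_{Q'}\,d\pi,\qquad2^j(\mathcal Lm_j)(0)=W_j\int(m_Q-m_{Q'})\,d\pi .
\tag{5.2}
$$
Label each pair by $i$ and by the least $k\ge j$ for which $Q'\subset[-2^{k+1},2^{k+1})$.

This measure is admissible. Its total mass is at most $C$, and $\pi(k\ge s)\le CE_s/E_j$ for $s\ge j$, both by (2.2). For $s<j$, the monotonicity of $J$ gives
$$
\begin{aligned}
W_j\,\pi(i\le s)=\sum_{x,y}(K-K_{s+1})&\le2\sum_d\min(d,2^j)\big(J(d)-J(d+2^{s+2})\big)\\
&\le2\sum_d\min(d,2^{s+2})J(d)\le CW_s .
\end{aligned}
$$

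Now write
$$
m_Q\wedge m_{Q'}=v\wedge(m_{Q'}-m_Q)+(m_Q-v)\wedge(m_{Q'}-v).
$$
We have $|p\wedge q|\le|p|\,|q^\perp|+|q|\,|p^\perp|$ and $|m_Q^\perp|\le|u_Q-v|$. So the last product is at most
$$
|m_Q-v|\,|u_{Q'}-v|+|m_{Q'}-v|\,|u_Q-v| .
$$
Formulas (5.1), (5.2) and Lemma 5.1 give
$$
\big\|(\mathcal Lm_j)(0)^\perp\big\|\le CE_j\mathcal Y .
\tag{5.3}
$$

**Step 3. Passage to the directions.** Put
$$
\tilde u(x)=\frac{m_j(x)}{\max\{|m_j(x)|,1/2\}} .
$$
This is a Lipschitz function of $m_j(x)$, so $|\tilde u(z)-\tilde u(0)|\le C\min\{1,2^{-j}|z|\}$. By (2.2), $|\mathcal L\tilde u|\le CE_j$. The event $|m_j(0)|<3/4$ has probability at most $Cg_j$. Its contribution to $\|\mathcal L\tilde u(0)\|$ is thus at most $CE_j\mathcal Y$.

On the complementary event $\tilde u(0)=v$. Since $m_j(0)^\perp=0$,
$$
\big|\mathcal L\tilde u(0)-(\mathcal Lm_j)(0)^\perp\big|\le\sum_{z\ne0}J(|z|)R_z,\qquad R_z=\big|\tilde u(z)-v-m_j(z)^\perp\big| .
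$$
Write $p=m_j(z)$ and $u=u_j(z)$. If $|p|\ge1/2$, then
$$
\tilde u(z)-v-p^\perp=-\tfrac12|u-v|^2v+(1-|p|)u^\perp .
$$
Also $1-|p|\le|p-v|$ and $|u-v|\le2|p-v|$. Hence in all cases
$$
R_z\le2\,|m_j(z)-v|\,|u_j(z)-v|+C\,\mathbf 1\{|m_j(z)|<1/2\}.
\tag{5.4}
$$

For $|z|>2^{j-3}$ we use (5.4) as it stands. By (2.2), the weights $J(|z|)/E_j$ on the pairs $(I_j(z),I_j(z))$ form an admissible measure. The indicator has norm at most $C\sqrt{g_j}$.

For $|z|\le2^{j-3}$ we have $|m_j(z)-m_j(0)|\le1/4$, and so $p\cdot v\ge1/2$. The indicator in (5.4) vanishes, and
$$
|u-v|\le C|p^\perp|=C\big|(m_j(z)-m_j(0))^\perp\big| .
$$
By the binary expansion of $|z|$, the difference $m_j(z)-m_j(0)$ is a sum of terms $\pm2^{i-j}m_{Q'}$, with at most two intervals $Q'$ of each length $2^i\le|z|$. Therefore
$$
R_z\le C\,|m_j(z)-v|\sum_{Q'}2^{i-j}|u_{Q'}-v| .
$$
After multiplication by $J(|z|)/E_j$ and summation over $z$, the intervals $Q'$ of length $2^i$ receive total weight at most $C2^{i-j}E_i/E_j=CW_i/W_j$. This measure is again admissible. By Lemma 5.1 and (5.3),
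$$
\|\mathcal L\tilde u(0)\|\le CE_j\mathcal Y .
\tag{5.5}
$$

**Step 4. Inversion of $\mathcal L$.** Let $|z|\le2^j$. We claim that
$$
|1-e^{\mathrm iz\varphi}|\le C\,\omega(\varphi)/E_j\qquad\text{for }|\varphi|\le\pi .
$$
Indeed, let $\pi2^{-s-1}<|\varphi|\le\pi2^{-s}$, so that $\omega(\varphi)\ge cE_s$. If $s\le j$, then $E_s\ge E_j/A$. If $s>j$, then $|z\varphi|\le\pi2^{j-s}$ and $E_s/E_j\ge2^{j-s}/A$. The claim follows in both cases.

The operator $\mathcal L$ has the symbol $\omega$. The spectral representation of the stationary sequence $\tilde u$ and (5.5) give
$$
\|\tilde u(z)-\tilde u(0)\|\le CE_j^{-1}\|\mathcal L\tilde u(0)\|\le C\mathcal Y .
$$
Finally, $\|\tilde u(0)-u_j(0)\|\le C\sqrt{g_j}$. Hence $V_j\le C\mathcal Y$, and Theorem 3.1 is proved. $\square$

## 6. Estimates in the Region of Large Oscillations. The Proof of Theorem 3.2.

The left side of (3.2) is at most $CE_k\le C2^DE_p$. So the inequality is trivial when $p\ge n$, and we assume $p<n$. We take $D\ge32$ and put $\eta=2^D\delta$. The number $\delta$ will be chosen at the end, in such a way that $\eta\le1$. The constants $C_1,\dots,C_4$ below depend only on $N,a,A$.

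**Step 1. The energy comparison.** Let $\Lambda$ be an interval of length $2^p$, divided into $2^D$ blocks $Q$ of length $2^k$. Put
$$
H^{\rm long}_\Lambda=H_\Lambda-\sum_QH_Q .
$$
For $y\notin\Lambda$ let $\vartheta_y=(E_s/E_p)^{1/2}$, where $s\ge p$ is the least integer with $\operatorname{dist}(y,\Lambda)\le2^s$. By (2.1) and (2.2), for $x\in\Lambda$
$$
\sum_{y\notin\Lambda}J(|x-y|)\,\vartheta_y^{-1}\le r_x^\Lambda+CE_p\le Cr_x^\Lambda .
\tag{6.1}
$$
For a unit vector $v$ define
$$
R_v=\sum_{x\in\Lambda,\ y\notin\Lambda}J(|x-y|)\,\vartheta_y\,|\sigma_y-v|^2 .
$$

Suppose that $\Lambda$ lies in one cell. Let $\Xi$ be the exchange energy between $\Lambda$ and the rest of this cell. Let $\Xi_v$ be the value of $\Xi$ when all spins in $\Lambda$ are replaced by $v$. We have
$$
\tfrac12|\sigma_x-\sigma_y|^2-\tfrac12|v-\sigma_y|^2=\tfrac12|\sigma_x-v|^2-(\sigma_x-v)\cdot(\sigma_y-v).
$$
The last product is at most $\vartheta_y^{-1}|\sigma_x-v|^2+\vartheta_y|\sigma_y-v|^2$ in absolute value. By (6.1),
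$$
|\Xi-\Xi_v|\le C_1U_{\Lambda,v}+R_v .
$$
Put $S_v=C_1U_{\Lambda,v}+2R_v$ and $C_2=C_1+1$. With the help of (2.6) we get
$$
\begin{aligned}
H_\Lambda+\Xi-H_\Lambda^{\rm long}+S_v&\ge\Xi_v+R_v+\sum_QH_Q,\\
H_\Lambda+\Xi&\le\Xi_v+R_v+\sum_Q(H_Q+C_2U_{Q,v}).
\end{aligned}
$$
The quantity $\Xi_v+R_v$ depends only on the spins outside $\Lambda$. Condition on these spins, and apply the two inequalities in the numerator and the denominator of the Gibbs expectation. This gives
$$
\big\langle e^{(H^{\rm long}_\Lambda-S_v)/T}\big\rangle\le e^{\Gamma_v/T},\qquad\Gamma_v=\sum_Q\big(F_Q[H_Q]-F_Q[H_Q+C_2U_{Q,v}]\big).
\tag{6.2}
$$
By (2.7), Hypothesis $I(n,\delta)$ and (2.1), $\mathbb E\Gamma_v\le AC_2\,\eta W_p$. By (2.5), $\operatorname{Var}\Gamma_v\le4\varepsilon^22^p$.

Fix a finite $\sqrt\eta$-net $\mathcal N$ of the unit sphere, and put $C_3=AC_2+1$. Define
$$
S_\Lambda=\min_{v\in\mathcal N}S_v,\qquad Z_\Lambda=\big(H_\Lambda^{\rm long}-S_\Lambda-C_3\eta W_p\big)_+ .
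$$
If $\Lambda$ lies in one cell, then Jensen's inequality and (6.2) yield
$$
\begin{aligned}
\langle Z_\Lambda\rangle&\le T\log\Big(1+\sum_{v\in\mathcal N}e^{(\Gamma_v-C_3\eta W_p)/T}\Big)\\
&\le T\log(1+|\mathcal N|)+\sum_{v\in\mathcal N}\big(\Gamma_v-\mathbb E\Gamma_v-\eta W_p\big)_+ .
\end{aligned}
$$
Since $(y-\theta)_+\le y^2/(4\theta)$ for $\theta>0$, each term of the last sum has expectation at most $\varepsilon^22^p/(\eta W_p)$.

The probability that $\Lambda$ meets two cells is at most $b_p$. In that case we use $Z_\Lambda\le H_\Lambda^{\rm long}\le C2^DW_p$. As $W_p\nu_p=T+\varepsilon^22^p/W_p$, we conclude that
$$
\mathbb EZ_\Lambda\le C(D,\delta)\,W_p(\nu_p+b_p).
\tag{6.3}
$$

**Step 2. A lower bound for the energy.** Let $\bar X_j(x)$ be the average of $X_j(z)$ over $x\le z<x+2^{p-2}$, and put
$$
\mathcal G(x)=\sum_{j=k}^{k+D/2+1}\frac{E_j}{E_p}\,\bar X_j(x).
$$
The variance $X_j(z)$ is at most the average of $|\sigma_y-\sigma_{y'}|^2$ over $y\in I_j(z)$ and $y'\in I_j(z+2^{j+1})$. Such pairs satisfy $2^j<y'-y<3\cdot2^j$. For $j\ge k$ their ends therefore lie in different blocks $Q$.

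A given pair occurs for at most two values of $j$, and for at most $2^j$ values of $z$. Hence
$$
cW_p\,\mathcal G(x)\le H_\Lambda^{\rm long}\le S_\Lambda+C_3\eta W_p+Z_\Lambda\qquad\text{if }\Lambda\supset[x,x+2^{p-1}).
\tag{6.4}
$$

**Step 3. Averaging over the position of $\Lambda$.** We average (6.4) over the intervals $\Lambda=[x',x'+2^p)$ with $x-2^{p-1}\le x'<x$. Put $v_0=u_k(x)$. Choosing a point of $\mathcal N$ within $\sqrt\eta$ of $v_0$, we get
$$
S_\Lambda\le2S_{v_0}+C\eta W_p .
$$
The expression $S_{v_0}$ is a weighted sum of the numbers $|\sigma_y-v_0|^2$. We estimate the averaged weights.

If $|y-x|\le2^{p+2}$, the weight is at most $C\sum_{d'\ge d}J(d')$, where $d\ge1$ is the distance from $y$ to the nearest site on the other side of the boundary of $\Lambda$. Its average over $x'$ is at most $CE_p$, by (2.2). If $2^s<|y-x|\le2^{s+1}$ with $s\ge p+2$, the weight is at most $CW_p2^{-s}(E_s/E_p)^{3/2}$.

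By (2.8), the average of $|\sigma_y-v_0|^2$ over $I_k(z)$ is at most $4X_k(z)+2|u_k(z)-v_0|^2$. Write $\operatorname{Av}_s$ for the average over $|z-x|\le2^{s+3}$. The average of $S_\Lambda$ over $x'$ is then at most
$$
CW_p\Big(\eta+\Theta(x)+\sum_{s\ge p}\Big(\frac{E_s}{E_p}\Big)^{3/2}\operatorname{Av}_s\bar X_k(z)\Big),
$$
where
$$
\Theta(x)=\sum_{s\ge p}\Big(\frac{E_s}{E_p}\Big)^{3/2}\operatorname{Av}_s|u_k(z)-u_k(x)|^2 .
$$

Now $\bar X_k\le(E_p/E_k)\,\mathcal G\le A2^{-aD}\mathcal G$. If $D_0$ is large enough, it follows that
$$
\mathcal G(x)\le\frac12\sum_zq(z)\,\mathcal G(x+z)+C_4\eta+C\,\Theta(x)+C\,\bar Z(x)/W_p .
$$
Here $q$ is a non-random probability distribution, and $\bar Z(x)$ is the average of $Z_\Lambda$ over $x'$. Subtract $2C_4\eta$ from both sides, take positive parts, and use stationarity. Since $\mathcal G$ is bounded, we obtain
$$
\mathbb E(\mathcal G-2C_4\eta)_+\le C\,\mathbb E\Theta+C\,\mathbb EZ_\Lambda/W_p .
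\tag{6.5}
$$
By Lemma 2.1(b) and the Schwarz inequality, for $|z-x|\le2^{s+3}$
$$
\|u_k(z)-u_k(x)\|^2\le C\sum_{i=k}^{s+1}(1+|i-p|)^2V_i^2 .
$$
Summing over $s$ with the help of (2.1), we get
$$
\mathbb E\Theta\le C\sum_{i\ge k}\chi(p,i)V_i^2 .
\tag{6.6}
$$

**Step 4. The choice of $\delta$.** Let $k\le j\le k+D/2$ and $x+2^{p-3}\le z<x+2^{p-2}$. By (2.9), $X_j(z)\le2X_{j+1}(z')$ for all $z'\in[z-2^j,z]$. Hence
$$
X_j(z)\le2^D\bar X_{j+1}(x)\le A2^D\mathcal G(x).
$$
Choose $\delta\le2^{-D}$ so that $4AC_44^D\delta\le t$. Then $X_j(z)>t$ is possible only if $\mathcal G(x)>4C_4\eta$. Averaging over these $z$, which make up half of the range in $\bar X_j(x)$, we find
$$
\sum_{j=k}^{k+D/2}E_jg_j\le2E_p\,\mathbb E\big[\mathcal G\,\mathbf 1\{\mathcal G>4C_4\eta\}\big]\le4E_p\,\mathbb E(\mathcal G-2C_4\eta)_+ .
$$
Together with (6.3), (6.5) and (6.6), this proves Theorem 3.2. $\square$

## 7. Summation over the Scales. The Proof of Theorem 3.3.

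Let $D\ge\max\{D_0,16/a\}$ be even. Until $D$ and $t$ are fixed below, $C$ does not depend on them. Given $j$ with $D\le j\le n$, introduce the weights
$$
w_i=\begin{cases}E_j,&i\le j,\\ 2^{-(i-j)/D}E_i,&i\ge j.\end{cases}
$$
By (2.1), for $i\le s$
$$
w_s\le Aw_i,\qquad w_i\le A\,2^{(s-i)/D}\,\frac{E_i}{E_s}\,w_s .
\tag{7.1}
$$
It follows that
$$
\sum_{i\ge0}w_i\,\kappa(i,s)\le Cw_s .
\tag{7.2}
$$
For $i\ge s$ this uses the first inequality in (7.1). For $i<s$ the second inequality bounds the $i$-th term by $C2^{(s-i)(1/D-a/8)}w_s$.

Put
$$
\mathcal V=\sum_iw_iV_i^2,\qquad\mathcal R=\sum_iw_i(\nu_i+b_i).
$$
Both sums are finite. Theorem 3.1 and (7.2) give
$$
\mathcal V\le Ct\,\mathcal V+C\sum_iw_ig_i+C\mathcal R .
\tag{7.3}
$$

To estimate the middle term, consider the windows $[k,k+D/2]$, $k\ge0$. With $p=k+D$ put
$$
\lambda_k=E_p\max_{k\le i\le k+D/2}\frac{w_i}{E_i}.
$$
By Theorem 3.2,
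$$
\sum_{i=k}^{k+D/2}w_ig_i\le C\lambda_k\sum_{s\ge k}\chi(p,s)V_s^2+C_*\lambda_k(\nu_p+b_p).
\tag{7.4}
$$
We claim that
$$
\lambda_k\le C2^{-a(p-s)/2}w_s\qquad\text{for }k\le s\le p .
\tag{7.5}
$$
Let $i$ lie in the window. If $i\le s$, then (7.1) gives $E_pw_i/E_i\le2A(E_p/E_s)w_s$. If $i>s$, then $w_i\le Aw_s$ and $E_p/E_i\le A2^{-aD/2}$. Since $p-s\le D$, both cases imply (7.5).

In particular $\lambda_k\le Cw_p$. Using (7.5) for $s\le p$ and (7.2) for $s>p$, we get
$$
\sum_{k\le s}\lambda_k\,\chi(k+D,s)\le Cw_s .
$$
Every $i\ge D/2$ belongs to $D/2+1$ windows. So the sum of (7.4) over $k$ yields
$$
\sum_{i\ge D/2}w_ig_i\le\frac CD\,\mathcal V+CC_*\mathcal R .
$$

For $i<D/2$ we use only the window $k=0$. The weights are constant on $[0,D]$, because $j\ge D$. Hence $\lambda_0\le A2^{-aD/2}w_D$, and by (7.2)
$$
\lambda_0\,\chi(D,s)\le CD^22^{-aD/2}w_s\le\frac CD\,w_s\qquad\text{for all }s .
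$$
Thus the indices $i<D/2$ satisfy the same bound, and (7.3) becomes
$$
\mathcal V\le C\Big(t+\frac1D\Big)\mathcal V+C(1+C_*)\mathcal R .
$$
Now fix $t$ and $D$ so that $C(t+1/D)\le1/2$, and take $\delta$ from Theorem 3.2. From here on all these numbers depend only on $N,a,A$, and $\mathcal V\le C\mathcal R$.

It remains to bound $\mathcal R$. We have $\sum w_i\nu_i\le AE_j\nu$. For $i\le n$, (7.1) gives
$$
w_ib_i\le A2^{(n-i)/D}\,\frac{W_i}{W_n}\,w_n .
$$
For $i>n$ we have $w_i\le(E_i/E_n)w_n$. By (2.1), $\sum w_ib_i\le Cw_n$. Therefore
$$
E_j\sum_{i<j}V_i^2\le\mathcal V\le C\big(E_j\nu+2^{-(n-j)/D}E_n\big).
$$
By Lemma 2.1(a) this implies (3.3). Theorem 3.3 is proved. $\square$

## 8. Estimates of the Boundary Free Energy. The Proof of Theorems 3.4 and 1.2.

Let $I=[0,2^n)$ and $j<n$. With $c_0=1/(4A)$ put
$$
\Phi_{n,j}=\mathbb EF_I[H_I]-\mathbb EF_I\Big[H_I+U_{I,\mathbf e}+c_0E_j\sum_{x\in I}|\sigma_x-\mathbf e|^2\Big].
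$$
Clearly $\Phi_n\le\Phi_{n,j}$. The next lemma bounds the cost of cutting $I$ into pieces of length $2^j$ and aligning them.

**Lemma 8.1.** *For every $0<\eta\le1$,*
$$
\Phi_{n,j}\le2^nE_j\Big(C\,\mathbb EX_{j+1}+C\eta^2+C2^{j-n}+C(\eta)\big(\nu_j+\sqrt{\nu_j}\big)\Big),
\tag{8.1}
$$
*where $\mathbb EX_{j+1}$ refers to the stationary sequence with cells of length $2^n$.*

**Proof.** Let $\mathcal N$ be a finite $\eta$-net of the unit sphere. For $0\le\zeta<2^j$ cut $I$ at the points of $\zeta+2^j\mathbb Z$. This produces at most $2^{n-j+1}$ pieces $Q$, and all but at most two of them have length $2^j$. Put
$$
\Pi_\zeta=\sum_Q\min_{v\in\mathcal N}U_{Q,v}.
$$
Let $\langle\cdot\rangle$ refer to $F_I[H_I]$. Jensen's inequality and (2.6) give
$$
\begin{aligned}
F_I[H_I]-2\langle\Pi_\zeta\rangle&\le F_I[H_I+2\Pi_\zeta]\\
&\le\sum_Q\Big(T\log|\mathcal N|+\max_{v\in\mathcal N}F_Q[H_Q+2U_{Q,v}]\Big).
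\end{aligned}
$$
The variables under the maximum have the same mean. By (2.5) the expectation of the maximum exceeds this mean by at most $|\mathcal N|^{1/2}\varepsilon2^{j/2}$.

By (2.6) and the bound $r_x^Q\ge c_0E_j$,
$$
\sum_QF_Q[H_Q+2U_{Q,\mathbf e}]\le F_I\Big[H_I+U_{I,\mathbf e}+c_0E_j\sum_{x\in I}|\sigma_x-\mathbf e|^2\Big].
$$
Consequently
$$
\Phi_{n,j}\le2\,\mathbb E\langle\Pi_\zeta\rangle+C(\eta)\,2^nE_j\big(\nu_j+\sqrt{\nu_j}\big).
$$

The two incomplete pieces contribute at most $CW_j$ to $\Pi_\zeta$. For a complete piece, take $v$ within $\eta$ of $\sigma_y$ and average over $y\in Q$. This gives
$$
\min_{v\in\mathcal N}U_{Q,v}\le2^{1-j}\sum_{x,y\in Q}r_x^Q\,|\sigma_x-\sigma_y|^2+C\eta^2W_j .
$$
Now average over $\zeta$. For fixed $x$, the weight $r_x^Q$ of the complete piece containing $x$ has average at most $CE_j$. The average of $\mathbb E\langle\Pi_\zeta\rangle$ is therefore at most
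$$
CE_j2^{-j}\sum_{x,y\in I,\ |x-y|<2^j}\mathbb E\langle|\sigma_x-\sigma_y|^2\rangle+C\eta^22^nE_j+CW_j .
$$
In terms of the stationary sequence, the double sum is at most
$$
2^n\sum_{|d|<2^j}\mathbb E|\sigma_0-\sigma_d|^2\le C2^{n+j}\,\mathbb EX_{j+1}.
$$
The last step holds because $2X_{j+1}$ is the average of $|\sigma_x-\sigma_y|^2$ over $x,y\in I_{j+1}(0)$. This proves (8.1). $\square$

**Proof of Theorem 3.4.** Let $q\ge1$ be an integer, to be chosen. Suppose that $n\ge q+D$ and that Hypothesis $I(n,\delta)$ holds. Apply Lemma 8.1 with $j=n-q$, and estimate $\mathbb EX_{j+1}$ by Theorem 3.3. Since $E_j/E_n\le A2^q$ and $W_j/W_n\le A2^{-aq}$, we get
$$
\frac{\Phi_n}{W_n}\le C\big(2^{-q/D}+2^{-aq}\big)+C2^q\eta^2+C(\eta)\,2^q\big(\nu+\sqrt\nu\big).
$$
Choose first $q$, then $\eta$, and then $\nu_*$, so that each of the three terms is at most $\delta/3$ for $\nu\le\nu_*$. These choices do not depend on $n$. Thus $I(n,\delta)$ implies $I(n+1,\delta)$ for all $n\ge q+D$.

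It remains to treat the finitely many indices $n<q+D$. We have $F_I[H_I]\le\varepsilon\sum_{x\in I}|h_x|$. To bound $F_I[H_I+U_{I,\mathbf e}]$ from below, restrict all spins to the cap $|\sigma_x-\mathbf e|\le\sqrt T$. For $T\le1$ this gives
$$
\Phi_n\le C2^n\big(\varepsilon+T\log(2/T)\big).
$$
Now $\varepsilon^2+T=\nu_0\le\nu$ and $W_n\ge1/A$. After decreasing $\nu_*$ we have $\Phi_n\le\delta W_n$ for all $n<q+D$. The theorem follows by induction. $\square$

**Proof of Theorem 1.2.** The lower bound in (1.4) is obvious if $M<1/2$. If $M\ge1/2$, it follows from (1.3), because $\omega\le C$ and $\int\omega^{-2}\ge cB$.

By (2.4), the upper bound will follow from $1-M\le C\nu$. Since $M\ge0$, we may assume $\nu\le\nu_*$. By Theorem 3.4, the estimate (3.3) then holds for all $n$.

Fix $j\ge D$ and put $\mu_j=2c_0E_j$. We have $U_{I,\mathbf e}\ge0$ and $|\sigma_x-\mathbf e|^2=2(1-\mathbf e\cdot\sigma_x)$. Hence
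$$
P(0)-P(\mu_j)+\mu_j\le\liminf_{n\to\infty}2^{-n}\Phi_{n,j}.
$$
By (3.3), $\limsup_{n\to\infty}\mathbb EX_{j+1}\le C\nu$. Lemma 8.1 therefore gives
$$
1-\frac{P(\mu_j)-P(0)}{\mu_j}\le C(\nu+\eta^2)+C(\eta)\big(\nu_j+\sqrt{\nu_j}\big).
$$
Let $j\to\infty$. Then $\mu_j\to0$, and $\nu_j\to0$ because $\sum\nu_j$ converges. We obtain $1-M\le C(\nu+\eta^2)$. As $\eta$ is arbitrary, Theorem 1.2 is proved. $\square$

## Appendix. Elementary Properties of the Coupling. The Proof of Corollary 1.3.

The inequalities (2.1) are Condition 2 with $r=2^i$ and $R=2^j$.

By monotonicity,
$$
\sum_{2^s\le d<2^{s+1}}J(d)\le E_s,\qquad\sum_{2^s\le d<2^{s+1}}d\,J(d)\le2W_s .
$$
Summing over $s$ by means of (2.1) gives (2.2).

Let $\pi2^{-j-1}<|\varphi|\le\pi2^{-j}$. The upper bound in (2.3) follows from (2.2) and the inequality $1-\cos d\varphi\le C2^{-j}\min(d,2^j)$. For $d\le2^j$ we have $1-\cos d\varphi\ge c4^{-j}d^2$ and $J(d)\ge J(2^j)$. Summing over these $d$ gives the lower bound.

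By (2.3), the integral of $\omega^{-2}$ over this range of $\varphi$ is comparable to $2^{-j}E_j^{-2}=l_j^{-2}$. So is the part of the series (1.2) with $2^j\le r<2^{j+1}$. This proves the comparison of $\int\omega^{-2}$, $\sum l_j^{-2}$ and $B$. Since $W_0=1$, (2.1) also gives $\sum W_j^{-1}\le C$, and (2.4) follows.

For the first coupling in Corollary 1.3,
$$
\frac{d\log J}{d\log r}=-\frac32+\frac{\gamma p}{1+\gamma\log r}\in\Big[-\frac74,-\frac54\Big].
$$
So Conditions 1 and 2 hold with $a=1/4$ and $A=1$. The series
$$
B=\sum_rr^{-1}(1+\gamma\log r)^{-2p}
$$
converges if and only if $p>1/2$.

For $J(r)=r^{-\alpha}$ the conditions hold with $a=\min\{\alpha-1,2-\alpha\}$ and $A=1$. The series $B=\sum r^{2\alpha-4}$ converges if and only if $\alpha<3/2$. In both cases the corollary follows from Theorems 1.1 and 1.2. $\square$
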